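\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}

\title{Collapse of the Langmuir condensate for Zakharov system on $\T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

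\begin{abstract}
We study the Zakharov system on the three dimensional torus:
\[
i\p_tu=-\De u+nu,\qquad \p_{tt}n=\De n+\De|u|^2,\qquad (t,x)\in[0,T)\times\T^3 .
\]
Its constant solution $(u,n)=(A,0)$ is the Langmuir condensate. We prove that the modulational instability of an intense condensate can end in collapse. For any $s$ and $\nu$ and all large $A$, some perturbation of size $A^{-\nu}$ in $H^s$ blows up in time $O(A^{-1}\log A)$. Moreover, the whole mass of the condensate is absorbed by finitely many point singularities.
\end{abstract}

\section{Introduction}

This paper is concerned with the Zakharov system on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{Z}\tag{Z}
\left\{
\begin{aligned}
&i\p_tu=-\De u+nu,\\
&\p_{tt}n=\De n+\De|u|^2 .
\end{aligned}
\right.
\end{equation}
The complex function $u$ is the envelope of the electric field in a plasma, and the real function $n$ is the fluctuation of the ion density.

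Zakharov \cite{Z72} proposed this model in order to explain how Langmuir waves are dissipated. Weak turbulence carries the waves to small wave numbers, where they are hardly damped, and they accumulate in a \emph{condensate}. The condensate is represented by the constant solution $(u,n)=(A,0)$. It is modulationally unstable \cite{VR}: the linearized equation has solutions proportional to $e^{\sigma t+i\xi\cdot x}$ with
\[
(\sigma^2+|\xi|^2)(\sigma^2+|\xi|^4)=2A^2|\xi|^4 ,
\]
and there is a root $\sigma>0$ when $0<|\xi|^2<2A^2$. According to Zakharov, the instability digs cavities in the ion density, the cavities trap the waves, and they shrink to points in finite time. This picture is the basis of the theory of strong Langmuir turbulence; see \cite{Ro,CCS}.

The mass $\norm{u}_{L^2}^2$ is conserved. For $s\geq2$, the system is locally well-posed in
\[
\cH^s:=H^s(\T^3)\times H^{s-1}(\T^3)\times H^{s-2}(\T^3),
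\]
and the existence time is bounded below in terms of the norm of $(u,n,n_t)(0)$. This is a special case of a result of Kishimoto \cite{Ki}, which allows arbitrary periods and positive coefficients.

The last stage of Zakharov's picture has been studied in many works. On $\R^2$, Glangetas and Merle \cite{GM} found self-similar blow-up solutions. Kishimoto and Maeda \cite{KM} transplanted them to $\T^2$, and Ghoul, Liu and Masmoudi \cite{GLM} recently proved their stability on $\R^2$. On $\R^3$, collapse is expected to follow a supersonic self-similar law \cite{ZS}. Masselin \cite{Ma} proved that the profiles exist, and Yin \cite{Yin} recently constructed radial solutions which blow up with these profiles. Merle \cite{Me96} showed that radial solutions of negative energy on $\R^2$ and $\R^3$ blow up in finite or infinite time, and Liu \cite{Liu} has shown that the time is finite. See also \cite{KS} for $\R^4$, and \cite{Wa} for blowup of rough solutions on $\T^2$.

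The constructions in \cite{GM,KM,Yin,KS} start from a cavity which is already collapsing, while the virial arguments need radial symmetry and decay at infinity. To our knowledge, no result connects the condensate to a collapse. Here we give such a connection.

\begin{Thm}\label{thm:main}
Let $s\geq2$ and $\nu>0$. There exist $A_0,C>0$ such that for every $A\geq A_0$, \eqref{Z} has a solution $(u,n,n_t)\in C([0,T);\cH^s)$, with $T\leq CA^{-1}\log A$ and $\int n=\int n_t=0$, for which the following hold.
\begin{enumerate}
\item[$(\mathrm{i})$] $\norm{(u,n,n_t)(0)-(A,0,0)}_{\cH^s}\leq A^{-\nu}$, and $\norm{u(t)}_{L^2}^2=(2\pi)^3A^2$.
\item[$(\mathrm{ii})$] As $t\to T$, each of the quantities
\[
(T-t)^{2/3}\norm{\nabla u(t)}_{L^2},\qquad (T-t)^{1/3}\norm{n(t)}_{L^2},\qquad (T-t)\norm{u(t)}_{L^\infty}
\]
has a finite positive limit.
\item[$(\mathrm{iii})$] Let $K=\lfloor2\pi A^{2/3}\rfloor$. As $t\to T$, in the sense of measures,
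\[
|u(t)|^2\rightharpoonup\frac{(2\pi)^3A^2}{K^3}\sum_{a\in(\Z/K\Z)^3}\delta_{2\pi a/K}.
\]
\end{enumerate}
\end{Thm}

\begin{Rem}
The smallness in $(\mathrm{i})$ is absolute, not relative to $A$. Thus the distance from the condensate to the set of blow-up data decays faster than any power of $A$, in every Sobolev norm. We do not prove that this distance is zero for a fixed $A$, and we make no claim about generic perturbations.
\end{Rem}

We explain the idea. At the spatial scale $A^{-2/3}$ and the time scale $A^{-1}$, the ion pressure is negligible and $u$ follows the ground state $\phi(n)$ of $-\De+n$. This is the supersonic adiabatic approximation of plasma physics, and it leads to $\p_{tt}n=\De\phi(n)^2$. The passage from the condensate to a collapse is a large deformation for this equation, so it cannot be treated by perturbation.

Our main observation is that, since the lowest eigenvalue is concave in $n$, the equation can be solved as a convex \emph{boundary value problem in time}. It follows that every smooth density of mean zero is reached by a solution which leaves the condensate at $t=-\infty$. We take as the target a very narrow self-similar cavity. Two maximum principles then show that the velocity $n_t$, which we cannot prescribe, is also close to the self-similar one. By varying the target we control all the unstable directions of the collapse, without knowing how many there are.

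The other tools are adapted from known ones. Second order equations governed by monotone operators go back to Barbu \cite{Ba} and Brezis \cite{Br}. Finitely many unstable modes are removed by a topological argument, as in \cite{CMM,MRRS}. The adiabatic approximation is improved by the usual iteration for slow manifolds \cite{Mac}; see \cite{FG,LRSS} for related adiabatic theorems, and \cite{GLM} for the use of $\phi(n)$ in two dimensions. Finally, we solve backward from the singular time around a very accurate approximate solution, in the spirit of \cite{Me90,Gr,KM,Yin}.

The plan is the following. In section \ref{sec:form}, we rescale the system and introduce the limit equation. In section \ref{sec:lin}, we linearize the limit equation at its self-similar solution. In section \ref{sec:convex}, we solve the boundary value problem. In section \ref{sec:app}, we construct approximate solutions of arbitrary order. In section \ref{sec:energy}, we correct them to exact solutions with a modified energy.

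We close this section with some notation. For $0<\ell\leq1$, let $\T^3_\ell=(\R/2\pi\ell^{-1}\Z)^3$. All norms are taken with respect to Lebesgue measure, so the Sobolev, product and interpolation inequalities on $\T^3_\ell$ are uniform in $\ell$. We put $\ip fg=\int f\bar g$, and $\norm f_{\dot H^{-1}}=\norm{\nabla\De^{-1}f}_{L^2}$ when $f$ has mean zero. The constants in $\lesssim$ and $O(\cdot)$ may depend on Sobolev indices. They never depend on $\ell$, $t$, or the parameters $\ep,\ka$ below. We fix a radial $\chi\in C_0^\infty(\{|x|<2\})$ with $0\leq\chi\leq1$ and $\chi=1$ on $|x|\leq1$, and put $\chi_\ell(y)=\chi(\ell y)$. Functions supported in $|y|<2/\ell$ are regarded as functions on both $\R^3$ and $\T^3_\ell$.

\section{Formulation}\label{sec:form}

Let $B=(2\pi)^{3/2}A$, so that $K=\lfloor B^{2/3}\rfloor$. The pair
\begin{equation}\label{unscale}
B\,u\big(B(t-T),Kx\big),\qquad K^2\,n\big(B(t-T),Kx\big)
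\end{equation}
solves \eqref{Z} if $(u,n)$ solves
\begin{equation}\label{Ze}
\left\{
\begin{aligned}
&i\ep\p_tu=-\De u+nu,\\
&\p_{tt}n=\ka^2\De n+\De|u|^2
\end{aligned}
\right.
\end{equation}
on $\T^3$ with $\ep=B/K^2$ and $\ka=K/B$. Note that $\ka\leq\ep$ and that $\ep$ is comparable to $A^{-1/3}$. The condensate becomes $((2\pi)^{-3/2},0)$ and has mass one. From now on, we consider \eqref{Ze} for arbitrary $0<\ka\leq\ep\leq1$.

The transformation
\begin{equation}\label{scale}
(u,n)\mapsto\big(\ell^{3/2}u(\ell^{3/2}t,\ell y),\ \ell^2n(\ell^{3/2}t,\ell y)\big)
\end{equation}
preserves the mass. It takes \eqref{Ze} to the same system on $\T^3_\ell$ with parameters $(\ep\ell^{1/2},\ka\ell^{1/2})$.

For a real $n\in H^2(\T^3_\ell)$, let $H_n=-\De+n$. Let $\la(n)$ be its lowest eigenvalue, $\phi(n)$ the positive normalized eigenfunction, and $\gap(n)>0$ the distance from $\la(n)$ to the rest of the spectrum. Let $R(n)$ be the operator which vanishes on $\phi(n)$ and inverts $H_n-\la(n)$ on $\phi(n)^\perp$. Put $\rho(n)=\phi(n)^2$. The limit equation is
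\begin{equation}\label{lim}
\p_{tt}n=\De\rho(n).
\end{equation}
It is invariant under \eqref{scale}.

We say that $n$ is \emph{$(k,\Gamma)$-admissible} if $\norm n_{H^k}<\Gamma$ and $\gap(n)>1/\Gamma$. The gap is Lipschitz with respect to $\norm n_{L^\infty}$, with constant $2$. By compactness, each bounded subset of $H^k(\T^3)$, $k\geq2$, is admissible for some $\Gamma$.

\begin{Lem}\label{lem:smooth}
Let $k\geq2$ and $0\leq j\leq k$. On the $(k,\Gamma)$-admissible set, $\la$, $\phi$ and $R$ are smooth maps from $H^k$ to $\R$, $H^{k+2}$ and $\mathcal L(H^j,H^{j+2})$, respectively. These maps and each of their derivatives are bounded uniformly in $\ell$.
\end{Lem}

\begin{proof}
The maps are bounded by the spectral theorem and elliptic regularity. Perturbation theory for a simple eigenvalue gives smoothness, together with
\begin{gather*}
\la'h=\ip h\rho,\qquad \phi'h=-R(h\phi),\\
R'h=-R(h-\la'h)R-\ip{\cdot}{R\phi'h}\phi-\ip{\cdot}{\phi}R\phi'h .
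\end{gather*}
Repeated use of these formulas bounds all the derivatives.
\end{proof}

In particular,
\begin{equation}\label{drho}
\rho'(n)h=-2\phi R(\phi h).
\end{equation}
On $\T^3$, this gives $\De\rho'(0)h=\ga^2h$ for $h$ of mean zero, where $\ga:=\sqrt2\,(2\pi)^{-3/2}$. This is the modulational instability in the limit equation.

Next we recall the self-similar profiles.

\begin{Prop}[\cite{Ma}; see also {\cite[Section 2.2]{Yin}}]\label{prop:profile}
There exist smooth radial functions $P>0$ and $N$ on $\R^3$, and $\omega>0$, such that $\norm P_{L^2}=1$ and
\[
(-\De+N)P=-\omega P,\qquad \tfrac29\big(2r^2\p_{rr}N+13r\p_rN+14N\big)=\De P^2 .
\]
The function $P$ and its derivatives decay exponentially, and $|\nabla^jN(y)|\lesssim(1+|y|)^{-2-j}$.
\end{Prop}

In \cite{Ma} the normalization is $\omega=1$. Ours is obtained by the dilation $(P(ay),a^2N(ay))$. There are infinitely many such profiles, and we fix any one of them.

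Since $P>0$, it is the ground state of $H_N$ on $\R^3$, and $0<\gap(N)\leq\omega$. We use the notation $\phi,\rho,R$ also for $N$ and its dilates, and we define $\rho'$ there by \eqref{drho}. For $t<0$, set
\[
\ell=\ell(t)=|t|^{2/3},\qquad n_*(t,x)=\ell^{-2}N(x/\ell).
\]
The second profile equation says that $n_*$ solves \eqref{lim} on $\R^3$.

Let $b_*$ be the smooth radial vector field with $\nabla\cdot b_*=n_*$. Then $\p_{tt}b_*=\nabla\rho(n_*)$, since both sides are radial fields with the same divergence. Integrating from $t=-1$, we see that $b_*$, $\p_tb_*$ and their spatial derivatives are bounded on $[-1,0)\times\{1\leq|x|\leq2\}$. We define a function of mean zero on $\T^3$ by
\[
\bar n:=\nabla\cdot(\chi b_*).
\]

To measure functions at the scale $\ell(t)$, we put $S_tf(y)=\ell^2f(\ell y)$ and $|f|_j=\norm{S_tf}_{H^j}$. For a function $q(t,x)$, we put
\[
\vec Sq(t)=(S_tq,\ |t|S_tq_t),\qquad [q]_j=|q|_j+|t|\,|q_t|_j .
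\]

We will prove the following result for \eqref{Ze}.

\begin{Thm}\label{thm:scaled}
Let $k\geq6$ be even, $\nu\geq1$, and $T_\ep=\nu\ga^{-1}\log(1/\ep)$. There exist $\eta,\ep_0>0$ such that for $0<\ka\leq\ep\leq\ep_0$, \eqref{Ze} has a solution in $C([-T_\ep,0);\cH^{k+1})$ with $\norm u_{L^2}=1$, $\int n=\int n_t=0$, and
\begin{equation}\label{start}
\norm{(u,n,n_t)(-T_\ep)-((2\pi)^{-3/2},0,0)}_{\cH^{k+1}}\lesssim\ep^\nu .
\end{equation}
Moreover, for $t$ near $0$ and some real $\Theta(t)$,
\begin{equation}\label{end}
\norm{e^{i\Theta(t)}\ell^{3/2}u(t,\ell\,\cdot)-\chi_\ell P}_{H^k(\T^3_\ell)}+[n-\bar n]_k\lesssim|t|^\eta .
\end{equation}
\end{Thm}

Let us first see that this implies the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:scaled} with $k\geq s$ and with an exponent $\nu'$ in place of $\nu$. Define the solution by \eqref{unscale} with $T=T_\ep/B$. The norm in (i) is $O(BK^{s+1}\ep^{\nu'})$, which is at most $A^{-\nu}$ if $\nu'$ and $A$ are large. Since $k\geq2$, \eqref{end} gives (ii). It also gives $|u(t)|^2\rightharpoonup\delta_0$ for the solution of \eqref{Ze}, and this is (iii).
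\end{proof}

We end this section by comparing the torus with the whole space.

\begin{Lem}\label{lem:loc}
There exists $t_0\in(-1/2,0)$ such that the following hold for $2t_0\leq t<0$ and all $j\geq0$, where $\bar N=S_t\bar n(t)$.
\begin{enumerate}
\item[$(\mathrm{i})$] We have $[\bar n]_j\lesssim1$, $\gap(\bar N)\gtrsim1$, and
\[
\norm{\phi(\bar N)-\chi_\ell P}_{H^j}+t^2|\p_{tt}\bar n-\De\rho(\bar n)|_j\lesssim\ell .
\]
\item[$(\mathrm{ii})$] If $h\in H^j(\R^3)$ and $\tilde h\in H^j(\T^3_\ell)$ agree on $|y|<1/\ell$, then
\[
\norm{\rho'(\bar N)\tilde h-\chi_\ell\rho'(N)h}_{H^{j+2}}+\norm{\rho'(N)h}_{H^{j+2}(|y|>1/\ell)}\lesssim\ell\big(\norm h_{H^j}+\norm{\tilde h}_{H^j}\big).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The first bound follows from $\bar n=\chi n_*+\nabla\chi\cdot b_*$. We have $\bar N=N$ for $|y|\leq1/\ell$. For $|y|\geq1/(2\ell)$, both functions and their derivatives are $O(\ell^2)$. Hence
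\begin{equation}\label{comm}
\norm{H_{\bar N}(\chi_\ell f)-\chi_\ell H_Nf}_{H^j}\lesssim\ell\norm f_{H^{j+2}} .
\end{equation}
Take a partition $\chi_1^2+\chi_2^2=1$ with gradients $O(\ell)$, such that $\chi_1$ is supported in $|y|<1/\ell$ and $\chi_2$ vanishes on $|y|<1/(2\ell)$. For $f\perp\chi_1P$, the IMS localization formula gives
\[
\ip{H_{\bar N}f}f\geq\big(-\omega+\gap(N)-C\ell^2\big)\norm f_{L^2}^2 .
\]
So for small $\ell$, at most one eigenvalue lies below $-\omega+\gap(N)/2$. By \eqref{comm}, $(H_{\bar N}+\omega)\chi_\ell P=O(\ell)$ in $H^j$. Therefore $\la(\bar N)=-\omega+O(\ell)$, the gap is bounded below, and $\phi(\bar N)=\chi_\ell P+O(\ell)$, first in $L^2$ and then in $H^j$ by elliptic regularity. The last bound follows from $\p_{tt}\bar n=\nabla\cdot(\chi\nabla\rho(n_*))$.

(ii) Assume $\norm h_{H^j}+\norm{\tilde h}_{H^j}=1$. Put $v=R(N)(Ph)$ and $\bar\phi=\phi(\bar N)$. By \eqref{comm}, (i) and the decay of $P$,
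\[
(H_{\bar N}-\la(\bar N))\chi_\ell v=\bar\phi\tilde h-\ip{Ph}P\bar\phi+O(\ell)\quad\text{in }H^j,\qquad\ip{\chi_\ell v}{\bar\phi}=O(\ell).
\]
Applying $R(\bar N)$, we get $\chi_\ell v=R(\bar N)(\bar\phi\tilde h)+O(\ell)$ in $H^{j+2}$. Now use \eqref{drho} and the decay of $P$.
\end{proof}

\section{Linearization at the Self-similar Solution}\label{sec:lin}

In this section we show that $n_*$ is unstable in only finitely many directions. We use the time variable $\tau=-\log|t|$.

Let $n^\circ$ be either $n_*$ on $\R^3$, or $\bar n$ on $\T^3$ with $t\geq2t_0$. For $0\leq\ka\leq1$, consider
\begin{equation}\label{lin}
\p_{tt}q=\ka^2\De q+\De\rho'(n^\circ)q+f,
\end{equation}
and put
\[
a_j:=\ell^{j+1/2}\big(\norm{\nabla^jq}_{L^2}^2+t^2\norm{\nabla^jq_t}_{L^2}^2+\ka^2t^2\norm{\nabla^{j+1}q}_{L^2}^2\big)^{1/2}.
\]

\begin{Lem}\label{lem:damp}
There exists $j_0\geq2$ such that for $j\geq j_0$,
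\[
\frac{d}{d\tau}a_j\leq-a_j+C_j\big(|q|_0+t^2|f|_j\big).
\]
\end{Lem}

\begin{proof}
For a potential $n$ and $v=R(\phi h)$, formula \eqref{drho} gives
\[
\De\rho'(n)h=2\rho h-2\ip h\rho\rho-4(n-\la)\phi v-4\nabla\phi\cdot\nabla v .
\]
We apply this with $n=S_tn^\circ$ and $h=S_tq$. Since $\norm v_{H^{j+1}}\lesssim\norm h_{H^{j-1}}$, we obtain
\[
t^2\ell^{j+1/2}\norm{\nabla^j\De\rho'(n^\circ)q}_{L^2}\leq C_0a_j+C_j|q|_{j-1}.
\]
Here $C_0=2\sup_t\norm{\rho(S_tn^\circ)}_{L^\infty}$ does not depend on $j$. The energy identity for the wave equation and $\ell=e^{-2\tau/3}$ then yield
\[
\frac d{d\tau}a_j\leq\Big(-\frac{2j+1}3+1+C_0\Big)a_j+C_j\big(|q|_{j-1}+t^2|f|_j\big).
\]
By interpolation, $C_j|q|_{j-1}\leq a_j+C_j'|q|_0$. It suffices to take $(2j_0+1)/3\geq C_0+3$.
\end{proof}

The equation $\p_{tt}h=\De\rho'(n_*)h$ is a linear ordinary differential equation in $H^j(\R^3)$. By scale invariance, the map $\vec Sh(-e^{-\sigma})\mapsto\vec Sh(-e^{-\sigma-\tau})$ does not depend on $\sigma$. It defines a strongly continuous group $U(\tau)=e^{\tau\Lambda}$ on $Y^j:=H^j(\R^3)\times H^j(\R^3)$.

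In the same way, $\p_{tt}h=0$ defines a group $U_0(\tau)$. Its solutions are affine in $t$, and so
\begin{equation}\label{free}
[h]_j(t)\lesssim|t/t'|^{1/3}\,[h]_j(t')\qquad(t'\leq t<0).
\end{equation}
The bound \eqref{free} holds on $\T^3$ as well.

\begin{Prop}\label{prop:split}
There exist $\eta\in(0,1/6)$ and a bounded projection $\Pi$ on $Y^{j_0}$, commuting with $U$, with the following properties. Its range $E$ is finite dimensional and is contained in every $Y^j$. For some inner product on $E$ and some $c>0$,
\begin{equation}\label{split}
\norm{U(\tau)(1-\Pi)}_{Y^{j_0}\to Y^{j_0}}\lesssim e^{-\eta\tau}\quad(\tau\geq0),\qquad((\Lambda+\eta)\xi,\xi)_E\geq c|\xi|_E^2\quad(\xi\in E).
\end{equation}
\end{Prop}

\begin{proof}
Let $j\geq j_0$, and let $Z_i\rightharpoonup0$ in the unit ball of $Y^j$. Write $h_i(\tau)$ for the first component of $U(\tau)Z_i$. Then
\[
U(\tau)Z_i=U_0(\tau)Z_i+\int_0^\tau U_0(\tau-\sigma)\big(0,\De\rho'(N)h_i(\sigma)\big)\,d\sigma .
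\]
Multiplication by $P$ is compact from $H^j$ to $L^2$, and hence so is $\De\rho'(N)$. By dominated convergence and \eqref{free},
\[
\limsup_{i\to\infty}\norm{U(\tau)Z_i}_{Y^0}\lesssim e^{-\tau/3}.
\]
By Lemma \ref{lem:damp}, the same bound holds in $Y^j$. Thus the essential norm of $U(\tau)$ on $Y^j$ is $O(e^{-\tau/3})$.

By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum of $\Lambda$ in $\Re z\geq-1/6$ then consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, if $0<\eta<1/6$ and no eigenvalue has real part $-\eta$, the spectral projection $\Pi_j$ for $\Re z>-\eta$ satisfies $U(\tau)(1-\Pi_j)=O(e^{-\eta\tau})$ on $Y^j$. We choose such an $\eta$ for $j=j_0$ and put $\Pi=\Pi_{j_0}$. The eigenvalues of $\Lambda+\eta$ on $E$ have positive real parts, so the required inner product exists.

Generalized eigenvectors in $Y^j$ are also generalized eigenvectors in $Y^{j_0}$. Hence the same $\eta$ works for all $j\geq j_0$, and $\Pi_jY^j\subset E$. For $Z\in Y^j$, the orbit of $\Pi(1-\Pi_j)Z\in E$ is $O(e^{-\eta\tau})$, so this vector is zero by \eqref{split}. Therefore $\Pi=\Pi_j$ on $Y^j$. Since $Y^j$ is dense and $E$ is finite dimensional, $E=\Pi Y^j\subset Y^j$.
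\end{proof}

We denote the closed unit ball of $E$ by $\cB$.

\section{Boundary Value Problem in Time}\label{sec:convex}

In this section, all densities on the torus have mean zero. In particular, $\la(n)\leq0$.

The variational principle gives $\la(\tilde n)\leq\la(n)+\ip{\tilde n-n}{\rho(n)}$. Adding the same inequality with $n$ and $\tilde n$ exchanged, we obtain
\begin{equation}\label{mono}
\ip{n-\tilde n}{\rho(n)-\rho(\tilde n)}\leq0 .
\end{equation}
We also need two identities for $w=\log\phi(n)$. Since $n-\la=\De w+|\nabla w|^2$, we have $\rho\nabla n=\nabla\cdot(\rho\nabla^2w)$, and
\begin{equation}\label{ident}
\ip n{\De\rho}=2\int\rho|\nabla^2w|^2,\qquad\De\rho=2\rho\,(n-\la+|\nabla w|^2).
\end{equation}

Our first maximum principle comes from \eqref{mono}.

\begin{Lem}\label{lem:comp}
Let $n,\tilde n$ be smooth on $(-\infty,t_1]\times\T^3$ and bounded in $L^2$. Suppose that $n$ solves \eqref{lim} and that $\p_{tt}\tilde n=\De\rho(\tilde n)+\nabla\cdot F$, where $F=0$ for $t$ near $-\infty$. Then $D=\norm{n-\tilde n}_{\dot H^{-1}}$ satisfies
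\[
D(t)\leq D(t_1)+(t_1-t)\int_{-\infty}^{t_1}\norm{F}_{L^2}\,dt' .
\]
\end{Lem}

\begin{proof}
By \eqref{mono}, $\frac12(D^2)''\geq\norm{\p_t(n-\tilde n)}_{\dot H^{-1}}^2-D\norm F_{L^2}$. Hence $D_\delta=(D^2+\delta)^{1/2}$ satisfies $D_\delta''\geq-\norm F_{L^2}$. The function
\[
D_\delta(t)-\int_t^{t_1}\!\!\int_{-\infty}^{t''}\norm{F(t')}_{L^2}\,dt'dt''
\]
is therefore convex. It is bounded on $(-\infty,t_1]$, so it is nondecreasing. Now let $\delta\to0$.
\end{proof}

We next show that every density can be reached from the condensate.

\begin{Prop}\label{prop:ancient}
For every $g\in C^\infty(\T^3)$ of mean zero, \eqref{lim} has a unique smooth solution on $(-\infty,0]$ such that $n(0)=g$ and
\begin{equation}\label{decay}
\norm{n(t)}_{H^j}+\norm{n_t(t)}_{H^j}\leq C_je^{\ga t}\qquad(j\geq0).
\end{equation}
It satisfies $\norm{n(t)}_{L^2}\leq\norm g_{L^2}$. On bounded subsets of $C^\infty$, the constants $C_j$ are uniform, and $g\mapsto(n,n_t)(t)$ is continuous with values in $C^\infty\times C^\infty$.
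\end{Prop}

\begin{proof}
Let $\mathbb P_J$ be the projection onto the frequencies $0<|\xi|\leq J$. Among paths in its range with $n(-J)=0$ and $n(0)=\mathbb P_Jg$, we minimize
\[
\int_{-J}^0\Big(\frac12\norm{n_t}_{\dot H^{-1}}^2-\la(n)\Big)dt .
\]
Since $\la\leq0$, a minimizer exists. It solves $\p_{tt}n=\mathbb P_J\De\rho(n)$. We derive bounds which are uniform in $J$.

{\bf Estimate in $L^2$.}
By \eqref{ident}, $\norm n_{L^2}^2$ is convex in $t$, so $\norm{n(t)}_{L^2}\leq\norm g_{L^2}$. It follows that $\la$ is bounded and that $\phi$ is bounded in $H^2$. The Harnack inequality holds uniformly for potentials bounded in $L^2$, because $2>3/2$ (see \cite{AS}). Hence $\phi\geq c>0$, and $w$ is bounded in $H^2$. Consequently,
\[
\norm n_{L^2}\leq\norm{n-\la}_{L^2}\leq\norm{\De w}_{L^2}+\norm{\nabla w}_{L^4}^2\lesssim\norm{\nabla^2w}_{L^2}.
\]
So $(\norm n_{L^2}^2)''\geq c^2\norm n_{L^2}^2$ for some $c>0$, and $\norm{n(t)}_{L^2}^2\leq e^{ct}\norm g_{L^2}^2$.

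{\bf Estimate in $H^j$.}
Let $j\geq1$, and suppose that $n$ is bounded in $H^{j-1}$. Then $\phi$ is bounded in $H^{j+1}$. By Agmon's inequality,
\[
\norm{\nabla\phi}_{L^\infty}\lesssim1+\norm n_{H^1}^{1/2},\qquad\text{and}\qquad\norm n_{L^\infty}\lesssim\norm n_{H^j}^{1/2}\quad\text{if }j\geq2 .
\]
We apply the product and commutator estimates to $\De\rho=2\rho(n-\la)+2|\nabla\phi|^2$. The norm $\norm n_{L^\infty}$ is not needed when $j=1$. This gives
\[
\norm{\nabla^j\De\rho-2\rho\nabla^jn}_{L^2}\lesssim1+\norm n_{H^j}^{1/2}.
\]
Since $\rho$ is bounded below, $(\norm{\nabla^jn}_{L^2}^2)''\geq c\norm{\nabla^jn}_{L^2}^2-C$. By the maximum principle, $n$ is bounded in $H^j$.

{\bf Passage to the limit.}
By the equation, $n_{tt}$ and hence $n_t$ are bounded in every $H^j$. A subsequence therefore converges to a smooth solution of \eqref{lim}. By interpolation, this solution is $O(e^{ct})$ in $H^j$ for some $c=c_j>0$.

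By Lemma \ref{lem:smooth}, $n_{tt}-\ga^2n=O(\norm n_{H^j}^2)=O(e^{2ct})$ in $H^j$. We may assume $2c\neq\ga$. Since $n$ is bounded, variation of constants gives $(n,n_t)=O(e^{\min(2c,\ga)t})$. After finitely many repetitions we reach \eqref{decay}. Uniqueness and continuity follow from Lemma \ref{lem:comp} with $F=0$, interpolation, and the equation.
\end{proof}

The constants in \eqref{decay} degenerate when $g$ concentrates, since $\rho$ is then exponentially small away from the cavity. Our second maximum principle is pointwise, and it does not use a lower bound for $\rho$.

\begin{Lem}\label{lem:point}
Let $n$ be as in Proposition \ref{prop:ancient}, and let $v(t,y)=\ell^2n(\ell^{3/2}t,\ell y)$ for a fixed $0<\ell\leq1$. If $\norm{v(0)}_{H^{j+2}(\T^3_\ell)}\leq\Gamma$, then
\[
M_j:=\sup_{t\leq0}\norm{v(t)}_{W^{j,\infty}}\leq C(j,\Gamma).
\]
\end{Lem}

\begin{proof}
The numbers $M_j$ are finite by \eqref{decay}. Let $\la,\phi,\rho,w$ refer to $v(t)$. By \eqref{ident},
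\begin{equation}\label{ode}
\p_{tt}v=2\rho\,(v-\la+|\nabla w|^2).
\end{equation}
We use the following fact, which is seen by looking at an interior extremum. If $f''=c(t)(f+r)$ on $(-\infty,0]$ with $c>0$ and $f(-\infty)=0$, then
\begin{equation}\label{max}
\sup|f|\leq\max\{|f(0)|,\sup|r|\}.
\end{equation}

We have $\norm{v(t)}_{L^2}\leq\Gamma$, and so $|\la|\lesssim1$. By the Harnack inequality, $\phi/\phi(y_0)$ is bounded above and below on $|y-y_0|<2$, uniformly in $y_0$, $t$ and $\ell$. The interior $W^{2,7/2}$ estimate for this function gives
\[
\norm{\nabla w}_{L^\infty}\lesssim1+\norm v_{L^{7/2}}\lesssim1+M_0^{3/7}.
\]
Applying \eqref{max} to \eqref{ode} at each $y$, we get $M_0\lesssim1+M_0^{6/7}$. Hence $M_0\lesssim1$.

Let $j\geq1$ and assume $M_{j-1}\lesssim1$. The interior $W^{j+1,p}$ and Schauder estimates for $\phi/\phi(y_0)$ give
\[
\norm{\nabla w}_{W^{j-1,\infty}}\lesssim1,\qquad\norm{\nabla w}_{W^{j,\infty}}\lesssim1+\norm v_{C^{j-1,1/2}}\lesssim1+M_j^{1/2}.
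\]
Apply $\p_y^\alpha$ with $|\alpha|=j$ to \eqref{ode}. Since $\rho=e^{2w}$, every term keeps the factor $\rho$. The derivatives of $w$ of order $j+1$ appear linearly. Thus
\[
\p_{tt}\p^\alpha v=2\rho\,(\p^\alpha v+r_\alpha),\qquad|r_\alpha|\lesssim1+M_j^{1/2}.
\]
By \eqref{max}, $M_j\lesssim1+M_j^{1/2}$, and the lemma follows by induction.
\end{proof}

We can now prove the key statement. Solutions leaving the condensate come close to the self-similar collapse, with a prescribed component in $E$.

\begin{Prop}\label{prop:match}
For small $|t_1|$, there are solutions $n_\xi$ $(\xi\in\cB)$ of \eqref{lim} on $(-\infty,t_1]$ with the following properties. They depend continuously on $\xi$. They satisfy \eqref{decay}, with constants which depend on $t_1$ but not on $\xi$. For every $j$,
\begin{equation}\label{match}
\lim_{t_1\to0}\ \sup_{\xi\in\cB}\big\lVert|t_1|^{-\eta}\vec S(n_\xi-\bar n)(t_1)-\chi_{\ell(t_1)}\xi\big\rVert_{H^j\times H^j}=0 .
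\end{equation}
\end{Prop}

\begin{proof}
The constants in this proof do not depend on $t_1$ or $\xi$.

{\bf The comparison function.}
Let $h$ solve $\p_{tt}h=\De\rho'(n_*)h$ on $\R^3$ with $\vec Sh(t_1)=|t_1|^\eta\xi$. By \eqref{split}, $|t|^{-\eta}\vec Sh(t)\in\cB$ for $t\leq t_1$. Put $b=\nabla\De^{-1}h$, so that $\p_{tt}b=\nabla\rho'(n_*)h$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\leq2t_0$ and to $1$ for $t\geq t_0$. Define
\[
\tilde b=\vartheta\chi\,(b_*+b),\qquad\tilde n=\nabla\cdot\tilde b,\qquad F=\p_{tt}\tilde b-\nabla\rho(\tilde n).
\]

For $t\geq t_0$, we have $\tilde n=\bar n+\chi h+\nabla\chi\cdot b$. With $\beta=\nabla\De^{-1}S_th\in L^6(\R^3)$,
\[
|\nabla\chi\cdot b|_j=\norm{\nabla\chi_\ell\cdot\beta}_{H^j}\lesssim\norm\beta_{L^6(|y|>1/\ell)}+\ell|h|_j .
\]
The same holds for $|t|b_t$. Since $E$ is finite dimensional, it follows that
\begin{equation}\label{tilde}
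[\tilde n-\bar n]_j\lesssim|t|^\eta,\qquad[\tilde n-\bar n-\chi h]_j=o(|t|^\eta)\quad(t\to0).
\end{equation}
After decreasing $|t_0|$ once, we may assume that the gap is bounded below on the segment between $S_t\bar n$ and $S_t\tilde n$.

For $t_0\leq t\leq t_1$, we have $F=\chi\nabla(\rho(n_*)+\rho'(n_*)h)-\nabla\rho(\tilde n)$. Expand $\rho(\tilde n)$ at $\bar n$ to second order. By Lemmas \ref{lem:smooth} and \ref{lem:loc},
\begin{equation}\label{F}
\norm{\ell^4F(t,\ell\,\cdot)}_{H^j}\lesssim|t|^{2\eta}+\ell\lesssim|t|^{2\eta}.
\end{equation}
In particular, $\norm F_{L^2}\lesssim|t|^{2\eta-5/3}$. Also, $F$ is bounded in $L^2$ on $[2t_0,t_0]$ and vanishes for $t\leq2t_0$. Therefore
\[
\int_{-\infty}^{t_1}\norm F_{L^2}\,dt\lesssim|t_1|^{2\eta-2/3}.
\]

{\bf Estimate for $n_\xi-\tilde n$.}
Let $n_\xi$ be the time translate of the solution in Proposition \ref{prop:ancient} for which $n_\xi(t_1)=\tilde n(t_1)$. Put $d=n_\xi-\tilde n$, and let $2t_1\leq t\leq t_1$. By Lemma \ref{lem:comp},
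\[
\norm{S_td}_{\dot H^{-1}}=|t|^{-1/3}\norm d_{\dot H^{-1}}\lesssim|t_1|^{2\eta}.
\]
By Lemma \ref{lem:point} with $\ell=\ell(t_1)$, the function $S_tn_\xi$ is bounded in $W^{J,\infty}$ for every $J$. The volume of $\T^3_\ell$ is $O(|t_1|^{-2})$. Hence $|d|_J\leq C_J|t_1|^{-1}$, with a power which does not depend on $J$. Interpolating with $J$ large, we obtain
\[
|d|_j\lesssim|t_1|^{3\eta/2}\qquad\text{for every }j .
\]
Since $d_{tt}=\De(\rho(n_\xi)-\rho(\tilde n))-\nabla\cdot F$, Lemma \ref{lem:smooth} and \eqref{F} give $t^2|d_{tt}|_j\lesssim|t_1|^{3\eta/2}$. These two bounds on $[2t_1,t_1]$ imply $[d]_j(t_1)\lesssim|t_1|^{3\eta/2}$. Together with \eqref{tilde}, this proves \eqref{match}.
\end{proof}

\section{Approximate Solutions}\label{sec:app}

We return to \eqref{Ze}. With $u=\exp(-i\ep^{-1}\int^t\la(n))\,\psi$, it becomes the case $r=0$ of
\begin{equation}\label{gauge}
\left\{
\begin{aligned}
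&\p_t\psi+i\ep^{-1}(H_n-\la(n))\psi=r,\\
&\p_{tt}n=\ka^2\De n+\De|\psi|^2 .
\end{aligned}
\right.
\end{equation}
We look for $\psi$ as a function of $z=(n,p)$, where $p$ stands for $n_t$. Starting from $\psi_0(z)=\phi(n)$, define
\begin{align*}
\rho_j&=|\psi_j|^2/\norm{\psi_j}_{L^2}^2,&X_j&=(p,\ \ka^2\De n+\De\rho_j),\\
\dot\psi_j&=\psi_j'(z)X_j,&\mu_j&=\ip{\dot\psi_j}{\phi},\\
G_j&=\dot\psi_j-\mu_j\psi_j,&\psi_{j+1}&=\phi+i\ep RG_j .
\end{align*}
We have $\ip{\psi_j}\phi=1$. Hence $\norm{\psi_j}_{L^2}\geq1$ and $G_j\perp\phi$. Also $\mu_0=0$, and $\psi_j(0)=\phi(0)$ by induction. The definitions make sense on each $\T^3_\ell$, and they commute with the scaling \eqref{scale}.

Let $\cW^k_\Gamma$ be the set of $(n,p)\in H^k\times H^{k-2}$ such that $n$ is $(k,\Gamma)$-admissible and $\norm p_{H^{k-2}}<\Gamma$. We say that a smooth map on $\cW^k_\Gamma$ is \emph{of order $\ep^j$} if it and each of its derivatives are $O(\ep^j)$, uniformly in $\ell$ and $\ka$.

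\begin{Lem}\label{lem:slow}
Set $\psi_{-1}=G_{-1}=\mu_{-1}=0$. If $k\geq2j+2$, then $\psi_j-\psi_{j-1}:\cW^k_\Gamma\to H^{k+2}$ is of order $\ep^j$. If $k\geq2j+4$, then $G_j-G_{j-1}:\cW^k_\Gamma\to H^k$ and $\mu_j-\mu_{j-1}$ are of order $\ep^j$.
\end{Lem}

\begin{proof}
The first claim for $j=0$ is Lemma \ref{lem:smooth}. Assume it up to $j$, and let $k\geq2j+4$. The map $X_j:\cW^k_\Gamma\to H^{k-2}\times H^{k-4}$ is of order $1$, and $X_j-X_{j-1}$ is of order $\ep^j$ when $j\geq1$. We use the hypothesis on $\cW^{k-2}_\Gamma$. It shows that $\dot\psi_j$ is of order $1$ in $H^k$, and that for $j\geq1$,
\[
\dot\psi_j-\dot\psi_{j-1}=(\psi_j-\psi_{j-1})'X_j+\psi_{j-1}'(X_j-X_{j-1})
\]
is of order $\ep^j$ in $H^k$. This gives the second claim for $j$. Finally, $\psi_{j+1}-\psi_j=i\ep R(G_j-G_{j-1})$, and $R$ gains two derivatives.
\end{proof}

Fix $m\geq2$ and an integer $\bar k\geq\max\{2m+4,j_0+2\}$. We consider the reduced equation $\p_tz=X_m(z)$, that is,
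\begin{equation}\label{red}
\p_{tt}n=\ka^2\De n+\De\rho_m(n,n_t).
\end{equation}
By Lemma \ref{lem:slow}, this is a semilinear wave equation in $H^{\bar k+1}\times H^{\bar k}(\T^3)$ whose nonlinearity is Lipschitz on bounded sets. Its solutions depend continuously on the data, and they continue as long as their norm stays bounded.

\begin{Prop}\label{prop:reduced}
Let $\nu\geq1$. There exist $t_1<0$ and $C,\ep_0>0$, depending on $m,\bar k,\nu$, such that for $0<\ka\leq\ep\leq\ep_0$, \eqref{red} has a solution of mean zero on $[-T_\ep,0)$ with
\[
\norm n_{H^{\bar k}}+\norm{n_t}_{H^{\bar k}}\leq Ce^{\ga t}\quad(t\leq t_1),\qquad[n-\bar n]_{\bar k}\leq C|t|^\eta\quad(t_1\leq t<0).
\]
\end{Prop}

\begin{proof}
We first take $|t_1|$ small, and then $\ep_0$ small. For $\xi\in\cB$, let $n$ be the solution of \eqref{red} which has the same Cauchy data as $n_\xi$ at $t=-T_\ep$.

{\bf Estimate on $[-T_\ep,t_1]$.}
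In this step the constants may depend on $t_1$. Put $d=n-n_\xi$ and
\[
a^2=\norm{d_t}_{H^{\bar k}}^2+\ka^2\norm{\nabla d}_{H^{\bar k}}^2+\ga^2\norm d_{H^{\bar k}}^2 .
\]
We have $d_{tt}-\ka^2\De d-\ga^2d=f$, where
\[
f=\ka^2\De n_\xi+\De(\rho_m-\rho_0)(n,n_t)+\De\big(\rho(n)-\rho(n_\xi)-\rho'(0)d\big).
\]
The map $\rho_m-\rho_0$ is of order $\ep$ and vanishes at $0$. So by \eqref{decay}, $\norm f_{H^{\bar k}}\lesssim e^{\ga t}(\ep+a)$ as long as $a\leq e^{\ga t}$. The energy identity gives $a'\leq\ga a+\norm f_{H^{\bar k}}$, and hence
\[
(e^{-\ga t}a)'\lesssim\ep+e^{\ga t}(e^{-\ga t}a).
\]
Since $\ep T_\ep\to0$, Gronwall's inequality shows for small $\ep$ that $n$ exists up to $t_1$, with
\begin{equation}\label{early}
a(t)\lesssim\ep T_\ep e^{\ga t}.
\end{equation}

{\bf Estimate after $t_1$.}
From here on, the constants do not depend on $t_1$. Put $q=n-\bar n$ and $\tau_1=-\log|t_1|$. With $a_{\bar k}$ as in Lemma \ref{lem:damp}, let
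\[
M(\tau)=[q]_{j_0}+a_{\bar k},\qquad\zeta(\tau)=e^{\eta\tau}\,\Pi\vec S(\chi q)\in E .
\]
Note that $[q]_{\bar k}\lesssim M$. By \eqref{match} and \eqref{early}, we can arrange that
\begin{equation}\label{init}
M(\tau_1)\lesssim e^{-\eta\tau_1},\qquad|\zeta(\tau_1)-\xi|_E\leq1/4\qquad(\xi\in\cB).
\end{equation}
We claim that $M\lesssim e^{-\eta\tau}$ as long as $|\zeta|_E\leq1/2$.

Suppose that $M\leq e^{-3\eta\tau/4}$ on some interval starting at $\tau_1$. The function $q$ solves \eqref{lin} with $n^\circ=\bar n$ and
\begin{align*}
f={}&\ka^2\De\bar n+\big(\De\rho(\bar n)-\p_{tt}\bar n\big)+\De(\rho_m-\rho_0)(n,n_t)\\
&+\De\big(\rho(n)-\rho(\bar n)-\rho'(\bar n)q\big).
\end{align*}
We rescale and use Lemmas \ref{lem:smooth}, \ref{lem:loc} and \ref{lem:slow}. This gives
\[
t^2|f|_{\bar k}\lesssim\ell+\ep\ell^{1/2}+M^2\lesssim e^{-3\eta\tau/2}.
\]
In the lower norm we treat the pressure as a source, using $t^2|\ka^2\De q|_{j_0}\lesssim\ell M$. By Lemma \ref{lem:loc} (ii),
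\[
\p_{tt}(\chi q)=\De\rho'(n_*)(\chi q)+f_1\quad\text{on }\R^3,\qquad\p_{tt}((1-\chi)q)=f_2\quad\text{on }\T^3,
\]
where $t^2|f_1|_{j_0}+t^2|f_2|_{j_0}\lesssim e^{-3\eta\tau/2}$. In particular,
\begin{equation}\label{zeta}
\frac{d\zeta}{d\tau}=(\Lambda+\eta)\zeta+O(e^{-\eta\tau/2}).
\end{equation}

By Duhamel's formula with \eqref{split} and \eqref{free}, both $(1-\Pi)\vec S(\chi q)$ and $\vec S((1-\chi)q)$ are $O(e^{-\eta\tau})$ in $H^{j_0}\times H^{j_0}$. If $|\zeta|_E\leq1/2$, we conclude that $[q]_{j_0}\lesssim e^{-\eta\tau}$. Lemma \ref{lem:damp} then gives $a_{\bar k}\lesssim e^{-\eta\tau}$. For large $\tau_1$ this improves the assumed bound on $M$, and the claim follows by continuity.

{\bf Choice of $\xi$.}
Suppose that for every $\xi\in\cB$ there is a first time $\tau^*(\xi)\in[\tau_1,\infty)$ at which $|\zeta|_E\geq1/2$. If $|\zeta(\tau^*)|_E=1/2$, then \eqref{zeta} and \eqref{split} give $\frac d{d\tau}|\zeta|_E^2>0$ at $\tau^*$, provided that $\tau_1$ is large. Hence $\tau^*$ is continuous, and so is
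\[
\cB\ni\xi\mapsto\zeta(\tau^*)/|\zeta(\tau^*)|_E\in\p\cB .
\]
By \eqref{init}, on $\p\cB$ we have $\tau^*=\tau_1$, and the map is homotopic to the identity there. This contradicts Brouwer's theorem.

So for some $\xi$, the bound $|\zeta|_E<1/2$ holds throughout the interval of existence. By the claim, this solution exists up to $t=0$ and has the required bounds.
\end{proof}

Let $n^a$ be the solution of Proposition \ref{prop:reduced}, and evaluate $\psi_m,G_j,\mu_m$ at $(n^a,n^a_t)$. Since $(H_{n^a}-\la)\psi_m=i\ep G_{m-1}$ and $\p_t\psi_m=\dot\psi_m$, we have
\[
\p_t\psi_m+i\ep^{-1}(H_{n^a}-\la)\psi_m=G_m-G_{m-1}+\mu_m\psi_m .
\]
Pairing this with $\psi_m$ gives
\[
\p_t\log\norm{\psi_m}_{L^2}=\Re\mu_m+\Re\ip{G_m-G_{m-1}}{\psi_m}/\norm{\psi_m}_{L^2}^2 .
\]
Choose $\theta(t)$ with $\theta'=-\Im\mu_m$, and set
\[
\psi^a=e^{i\theta}\psi_m/\norm{\psi_m}_{L^2}.
\]
Then $(\psi^a,n^a)$ solves \eqref{gauge} with
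\begin{equation}\label{res}
r=r_0-\Re\ip{r_0}{\psi^a}\,\psi^a,\qquad r_0=e^{i\theta}(G_m-G_{m-1})/\norm{\psi_m}_{L^2}.
\end{equation}
By Lemma \ref{lem:slow}, $r=O(\ep^m)$ in $H^{\bar k}$ for $t\leq t_1$. For $t\geq t_1$, after the scaling \eqref{scale} with $\ell=\ell(t)$, the error is $O(\ep^m|t|^{m/3})$ in $H^{\bar k}(\T^3_\ell)$.

\section{Modified Energy}\label{sec:energy}

It remains to remove the error $r$. In the equation for $\psi-\psi^a$, the term $\ep^{-1}(n-n^a)\psi^a$ is large, and it also loses derivatives. Both difficulties disappear if we use the unknown
\[
W=L\psi-\phi(n),\qquad L=H_n-\la(n)+1 .
\]
This is related to the use of $\p_tu$ as an unknown by Ozawa and Tsutsumi \cite{OT}. Energies built from powers of the Schr\"odinger operator also appear in \cite{Yin}.

For two pairs $(\psi,n)$ and $(\psi^a,n^a)$, put $q=n-n^a$ and
\[
\cD(t)=\norm{\psi-\psi^a}_{H^{k+2}}+\norm q_{H^k}+\norm{q_t}_{H^k}+\ka\norm{\nabla q}_{H^k}.
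\]

\begin{Lem}\label{lem:stab}
Let $k\geq2$ be even and $\Gamma\geq1$. There exist $\delta>0$ and $C_1\geq2$, depending only on $k$ and $\Gamma$, with the following property. Let $I=[t'',t']$ have length at most $1$. Let $(\psi^a,n^a)$ be a solution of \eqref{gauge} on $I\times\T^3_\ell$, continuous in $\cH^{k+2}$. Assume that on $I$, the density $n^a$ is $(k,\Gamma)$-admissible, $\norm{n^a_t}_{H^k}\leq\Gamma$, and
\begin{equation}\label{near}
\norm{e^{i\alpha}\psi^a-\phi(n^a)}_{H^{k+2}}\leq\Gamma\ep\qquad\text{for some constant }\alpha\in\R .
\end{equation}
Let $(\psi,n)$ be the solution of \eqref{gauge} with $r=0$ and with given data at $t'$. If
\[
\sigma:=\cD(t')+\sup_I\norm r_{H^{k+2}}\leq\delta,
\]
then $(\psi,n)$ exists on $I$, and $\sup_I\cD\leq C_1\sigma$.
\end{Lem}

\begin{proof}
Multiplying $\psi$ and $\psi^a$ by $e^{i\alpha}$, we may assume $\alpha=0$. We work on an interval on which $\cD$ is so small that the segment from $n^a$ to $n$ is $(k,2\Gamma)$-admissible.

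Since $(L-1)\phi=0$, we have
\[
\p_tW+i\ep^{-1}(L-1)W=Q,\qquad Q=\big(n_t-\ip{n_t}{\rho(n)}\big)\psi+R(n)\big(n_t\phi(n)\big).
\]
The quantities $W^a,L^a,Q^a$ of the approximate solution satisfy the same equation with the additional source $L^ar$. So $V=W-W^a$ solves
\begin{equation}\label{V}
\p_tV+i\ep^{-1}(L-1)V=-i\ep^{-1}(L-L^a)W^a+Q-Q^a-L^ar .
\end{equation}
The operator $L-L^a$ is multiplication by $q-\la(n)+\la(n^a)$. By \eqref{near}, $W^a=L^a(\psi^a-\phi(n^a))$ is $O(\ep)$ in $H^k$, which cancels the factor $\ep^{-1}$. By Lemma \ref{lem:smooth}, the right hand side of \eqref{V} is therefore $O(\cD+\sigma)$ in $H^k$.

Define the modified energy by
\[
\mathcal E^2=\norm{L^{k/2}V}_{L^2}^2+\norm q_{H^k}^2+\norm{q_t}_{H^k}^2+\ka^2\norm{\nabla q}_{H^k}^2 .
\]
Since $L\geq1$, the norm $\norm{L^{k/2}V}_{L^2}$ is equivalent to $\norm V_{H^k}$, by elliptic regularity. Also $V=L(\psi-\psi^a)+O(\norm q_{H^k})$ in $H^k$. Hence $\mathcal E$ is comparable to $\cD$.

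Apply $L^{k/2}$ to \eqref{V}. The operator $L-1$ is self-adjoint and commutes with $L^{k/2}$, so it does not contribute to the $L^2$ estimate. Further,
\[
\norm{(\p_tL^{k/2})V}_{L^2}\lesssim\norm V_{H^k},\qquad\norm{q_{tt}-\ka^2\De q}_{H^k}\lesssim\norm{\psi-\psi^a}_{H^{k+2}} .
\]
We obtain $|\frac d{dt}\mathcal E^2|\lesssim\mathcal E^2+\sigma^2$. For small $\delta$, the lemma follows from Gronwall's inequality, continuity, and local well-posedness in $\cH^{k+2}$.
\end{proof}

We now complete the construction. The essential point is that the growth rate of errors does not depend on the order $m$ of the approximation.

\begin{proof}[Proof of Theorem \ref{thm:scaled}]
Let $m$ be large, to be fixed below. Let $(\psi^a,n^a)$ be the approximate solution of section \ref{sec:app}, with $\bar k\geq k+2$. In this proof, $C$ may depend on $m$, and $\ep_0$ is small depending on $m$.

{\bf Hypotheses of Lemma \ref{lem:stab}.}
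By Proposition \ref{prop:reduced} and Lemma \ref{lem:loc}, there are $\Gamma_0$, independent of $m$, and times $-T_2<t_2<0$, depending on $m$ but not on $\ep$, with the following property. The density $n^a$ is $(k,\Gamma_0)$-admissible, and $\norm{n^a_t}_{H^k}<\Gamma_0$, in each of two situations:
\begin{enumerate}
\item[(a)] on $[-T_\ep,-T_2]$;
\item[(b)] on $I_j=[2^{1-j}t_2,2^{-j}t_2]$, $j\geq1$, after the scaling \eqref{scale} which maps $I_j$ to $[-2,-1]$.
\end{enumerate}
By Lemma \ref{lem:slow}, $\psi_1-\phi$ and $\mu_1$ are $O(\ep)$ there, with constants which depend only on $k$ and $\Gamma_0$. Also $\psi_m-\psi_1$ and $\mu_m-\mu_1$ are bounded by $C\ep^2\leq\ep$. In case (b), $\ep$ stands here for the rescaled parameter.

Hence \eqref{near} holds on each interval of length at most $1$ in (a), and on each rescaled $I_j$, with $\Gamma$ independent of $m$. We take for $\alpha$ the value of $-\theta$ at an endpoint. On $[-T_2,t_2]$, the hypotheses hold with some $\Gamma$ which depends on $m$.

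Let $C_1$ be the constant of Lemma \ref{lem:stab} for cases (a) and (b). We enlarge it to account for the change of scale from $I_j$ to $I_{j-1}$. It does not depend on $m$, so we can fix $m$ such that
\[
2^{m/3}\geq2C_1,\qquad m\geq\nu+\nu\ga^{-1}\log C_1 .
\]

{\bf Uniform estimate.}
For $J\geq1$, let $(\psi^J,n^J)$ be the solution of \eqref{gauge} with $r=0$ which has the same data as $(\psi^a,n^a)$ at $t=2^{-J}t_2$. We solve backward in time. Let $\cD_j$ be the supremum of the rescaled $\cD$ on $I_j$, and let $\cD_{J+1}=0$. By Lemma \ref{lem:stab} and \eqref{res},
\[
\cD_j\leq C_1\big(\cD_{j+1}+C\ep^m2^{-jm/3}\big).
\]
By downward induction and the first condition on $m$,
\begin{equation}\label{D1}
\cD_j\leq C\ep^m2^{-jm/3}\qquad(1\leq j\leq J).
\end{equation}
Crossing $[-T_2,t_2]$ costs a factor $C$. Crossing $[-T_\ep,-T_2]$ takes at most $T_\ep+1$ steps with the constant $C_1$. Thus
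\begin{equation}\label{D2}
\cD(t)\leq C\ep^mC_1^{T_\ep}\leq C\ep^\nu\qquad(-T_\ep\leq t\leq t_2).
\end{equation}
For small $\ep$, these bounds also verify the smallness condition of Lemma \ref{lem:stab} at every step. They are uniform in $J$.

{\bf Passage to the limit.}
For fixed $\ep$ and $\ka$, the solutions are bounded in $\cH^{k+2}$ on compact subsets of $[-T_\ep,0)$. By the equation and the Ascoli--Arzel\`a theorem, a subsequence converges in $\cH^{k+1}$, locally uniformly in time. The limit solves \eqref{gauge} with $r=0$ and satisfies \eqref{D1} and \eqref{D2}. It has $\norm\psi_{L^2}=1$ and $\int n=\int n_t=0$.

At $t=-T_\ep$, Proposition \ref{prop:reduced} gives $(n^a,n^a_t)=O(\ep^\nu)$. Since $\psi_m(0)=(2\pi)^{-3/2}$, we also have $e^{-i\theta}\psi^a=(2\pi)^{-3/2}+O(\ep^\nu)$. With \eqref{D2}, this gives \eqref{start}, once the constant phase of $u$ is suitably chosen. Finally, \eqref{end} follows from \eqref{D1}, Proposition \ref{prop:reduced}, and Lemmas \ref{lem:smooth}, \ref{lem:loc} and \ref{lem:slow}.
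\end{proof}

\end{document}
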